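# The $L^2$-torsion function and the growth of instanton Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed oriented irreducible 3-manifold with a hyperbolic piece in its geometric decomposition. By a theorem of Lê, the $L^2$-torsion of $M$ bounds the growth of torsion in the first homology of finite coverings. We prove a nonabelian counterpart. For all sufficiently deep finite coverings $N$ of $M$, the framed instanton Floer homology of $N$ has dimension at most $\exp\big((1+o(1))\operatorname{vol}(N)/2\pi\big)$.

## 0. Introduction

The Alexander polynomial has two well-known refinements that detect the Thurston norm. One is the $L^2$-torsion function of Li–Zhang and Dubois–Friedl–Lück [11]. Its degree was computed by Friedl–Lück [12] and independently by Liu [19]. The other is Floer homology, for instance the instanton homology of Kronheimer–Mrowka [17].

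The first refinement also sees geometry. By Lück–Schick [21], its value at $t=1$ is
$$\rho^{(2)}(\widetilde M)=-\frac{\operatorname{vol}(M)}{6\pi}, \tag{0.1}$$
where $\operatorname{vol}(M)$ is the total volume of the hyperbolic pieces. Relating the second refinement to hyperbolic geometry is a long-standing problem. In this paper we use the first to bound the second.

The model is a theorem of Lê [18]. For an exhausting tower of finite regular coverings $M_i\to M$ it gives
$$\limsup_{i\to\infty}\frac{\ln|\operatorname{tors}H_1(M_i;\mathbb Z)|}{[M_i:M]}\le\frac{\operatorname{vol}(M)}{6\pi}.$$
See [4] and [20] for the conjectures behind it. For a rational homology sphere, $|H_1|$ is the number of flat $U(1)$-connections. It is also the Euler characteristic of the framed instanton homology $I^\#$, which is built from perturbed flat $SU(2)$-connections [23]. Our main result bounds the whole of $I^\#$.

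**Theorem 0.2.** *Let $M$ be a closed irreducible 3-manifold with $\operatorname{vol}(M)>0$. For every $\varepsilon>0$ there is a finite covering $M_\varepsilon\to M$ such that every finite covering $N\to M$ that factors through $M_\varepsilon$ satisfies*
$$\frac{\ln\dim I^\#(N)}{[N:M]}\le\frac{\operatorname{vol}(M)}{2\pi}+\varepsilon .$$

Call a tower $(M_i)$ *cofinal* if every finite covering of $M$ is covered by some $M_i$.

**Corollary 0.3.** *Every cofinal tower of finite coverings of a closed hyperbolic 3-manifold satisfies*
$$\limsup_{i\to\infty}\frac{2\pi\cdot\ln\dim I^\#(M_i)}{\operatorname{vol}(M_i)}\le 1 .$$

Thus Floer homology gives asymptotic lower bounds for the volume. The constant is Lê's constant multiplied by $\dim SU(2)=3$. An exponential bound whose rate depends on a Heegaard diagram of $M$ follows from Baldwin–Li–Ye [3]. We know of no earlier bound for Floer homology in terms of an $L^2$-invariant.

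The result falls short of a limit formula. We prove no lower bound and do not claim that the constant is optimal. Unlike Lê, we also do not treat all exhausting towers; see Remark 5.3.

Lê's argument is linear and does not apply to $SU(2)$. Our proof has three ingredients.

1. The $L^2$-torsion function of a mapping torus describes the singular values of the iterated Fox matrices of the monodromy. This rests on Haagerup–Schultz [14]; compare Deninger [9].
2. In a deep covering, these singular values control the derivative of the monodromy at *every* almost flat connection.
3. The dimension of $I^\#$ of a $d$-sheeted covering is at most $C^d$ times a Jacobian coming from a Heegaard splitting, where $C$ does not depend on the gluing map.

The third ingredient, Theorem 4.1, is the main step. The idea of bounding Floer homology by averaging over perturbations and applying a Crofton inequality appears in Çineli–Ginzburg–Gürel [8] and Bae–Lee [2]. There the symplectic manifold is fixed. Here its dimension grows linearly with $d$, and we must keep the constant exponential in $d$. We do so by adding one summand $T^3$ for each sheet, which makes gauge fixing local. The Virtual Fibering Theorem [1, 22, 24] then gives Theorem 0.2.

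**Conventions and notations.** Closed 3-manifolds and their coverings are connected and oriented. Floer homology has complex coefficients. We identify $SU(2)$ with the unit quaternions, with the round metric, and $\mathfrak{su}(2)$ with the imaginary quaternions. Tangent bundles of Lie groups are trivialized by right translation. We write $\ln^+=\max\{0,\ln\}$.

For a linear map $L$ between Euclidean spaces, let $J(L)$ be the product of its singular values, whose number is the smaller of the two dimensions. Let $\Lambda(L)$ be the product of the singular values exceeding $1$. This is the norm of the map induced on the full exterior algebra, so $\Lambda(LL')\le\Lambda(L)\Lambda(L')$.

## 1. Review of the $L^2$-torsion function and instanton homology

### 1.1. Determinants and Brown measures

Let $\pi$ be a countable group. We use the standard trace on $M_m(\mathcal N(\pi))$, with $\operatorname{tr}(1)=m$, and put $\ln\det T=\operatorname{tr}\ln|T|$. The *Brown measure* $\mu_T$ of $T$ is the compactly supported measure of mass $m$ on $\mathbb C$ satisfying
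$$\ln\det(\lambda-T)=\int\ln|\lambda-\zeta|\,d\mu_T(\zeta)$$
for all $\lambda\in\mathbb C$; see [7].

**Theorem 1.1** (Haagerup–Schultz [14, Theorem 8.1]). *The operators $|T^k|^{1/k}$ converge strongly. The spectral distribution of the limit is the image of $\mu_T$ under $\zeta\mapsto|\zeta|$.*

The theorem is stated in [14] for $\mathrm{II}_1$-factors. It applies here because $M_m(\mathcal N(\pi))$ embeds in one, compatibly with the normalized traces.

### 1.2. The $L^2$-torsion function of a mapping torus

Let $F$ be a closed oriented surface of genus $h\ge1$. Let $M$ be the mapping torus of an orientation-preserving diffeomorphism $f$ of $F$. We may assume that $f$ is the identity on a disc $\Delta$. Choose disjoint discs $D_0,D_1$ in the interior of $\Delta$, and a base point on $\partial D_1$.

The group $P=\pi_1(F\setminus\operatorname{int}D_1)$ is free on generators $x_1,\dots,x_{2h}$. The automorphism $f$ of $P$ fixes the boundary loop $\partial$, and
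$$\pi_1(F)=P/\langle\!\langle\partial\rangle\!\rangle,\qquad \pi:=\pi_1(M)=\langle\pi_1(F),z\mid zxz^{-1}=f(x)\rangle .$$
Let $\phi\colon\pi\to\mathbb Z$ vanish on $\pi_1(F)$ and send $z$ to $-1$. Consider the Fox matrices
$$A_k=\big(\partial f^k(x_i)/\partial x_j\big)_{i,j}\in M_{2h}(\mathbb ZP).$$
We use the same symbols for their images over $\mathbb Z\pi$, and put $T=z^{-1}A_1$.

The cellular chain complex of $\widetilde M$ is the mapping cone of a chain map given by $1-z^{-1}$, $1-T$ and $1-z^{-1}$ in degrees $0$, $1$ and $2$. Hence the $\phi$-twisted $L^2$-torsion function, with the conventions of [12], is represented by
$$\rho(t)=2\ln^+(t)-\ln\det(1-tT). \tag{1.2}$$
See [11, Section 8]. By (0.1), we have $\ln\det(1-T)=\operatorname{vol}(M)/6\pi$.

### 1.3. Instanton homology

Let $Z$ be a closed 3-manifold, and let $\gamma\subset Z$ be a link meeting some closed oriented surface in an odd number of points. Floer's group $I_*(Z,\gamma)$ is the Morse homology of the Chern–Simons functional for the $U(2)$-bundle with determinant dual to $\gamma$, modulo gauge transformations of determinant one.

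Its critical points are the conjugacy classes of homomorphisms $\pi_1(Z\setminus\gamma)\to SU(2)$ sending the meridians of $\gamma$ to $-1$. We call these *twisted flat connections*.

Let $\gamma_0\subset T^3$ be a circle factor. For any closed $Y$ and any link $\gamma\subset Y$, the group $I_*(Y\#T^3,\gamma\cup\gamma_0)$ consists of two copies of the *framed instanton homology* $I^\#(Y,\gamma)$. We omit $\gamma$ if it is empty.

We need the following standard facts. For (1) see [23, Sections 7 and 9]. For (2) see [10, Chapter 5] and [5].

**Theorem 1.3** (Properties of instanton homology).

1. *We have $I^\#(Y\#Y',\gamma\cup\gamma')\cong I^\#(Y,\gamma)\otimes I^\#(Y',\gamma')$, and $I^\#(T^3,\gamma_0)\ne0$.*
2. *If all critical points of a holonomy perturbation of the Chern–Simons functional are nondegenerate, their number is at least $\dim I_*(Z,\gamma)$.*

### 1.4. Holonomy perturbations along curves in a surface

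Let $\kappa$ run through the components of a framed link in $Z\setminus\gamma$, and choose real numbers $\tau_\kappa$. For each $\kappa$, take the real part of the holonomy along its parallel copies and average over a transverse disc. Add these functions, with coefficients $\tau_\kappa$, to the Chern–Simons functional.

With a suitable normalization, the critical points correspond to the twisted flat connections on the link complement that satisfy
$$\operatorname{hol}(\text{meridian of }\kappa)=\exp\big(\tau_\kappa\cdot\operatorname{Im}\operatorname{hol}(\text{longitude of }\kappa)\big). \tag{1.4}$$
The kernel of the Hessian is the space of solutions of the linearized equations modulo infinitesimal conjugation. See [5] and [15].

Suppose that $\kappa$ is a simple closed curve in a level of a collar $\Sigma\times[0,1]\subset Z$, with the surface framing. By (1.4), the connection on one end of the collar determines the connection on the other end. One cuts the flat bundle along $\kappa$ and reglues it by $\exp(\tau_\kappa\operatorname{Im}\operatorname{hol}\kappa)$.

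This operation is Goldman's *twist flow* [13]; see Herald–Kirk [16]. It changes the holonomy of a path by inserting this factor, or its inverse, at each crossing with $\kappa$. Curves in successive levels give the composition of the flows.

## 2. Calculating the $L^2$-torsion function from singular values

We keep the notation of Subsection 1.2. For $t>0$ put
$$a_k(t)=\tfrac12\ln\det\big(1+t^{2k}A_k^*A_k\big),\qquad a_k=a_k(1).$$

**Theorem 2.1.** *For all $t>0$ we have*
$$\lim_{k\to\infty}\frac{a_k(t)}{k}=2\ln^+(t)-\rho(t).$$
*In particular, $a_k/k$ converges to $\operatorname{vol}(M)/6\pi$.*

*Proof.* The chain rule gives $A_{k+1}=f(A_k)A_1$. By induction $T^k=z^{-k}A_k$, so $|T^k|=|A_k|$. For $s\ge0$ we have
$$0\le\tfrac12\ln(1+s^2)-\ln^+(s)\le\tfrac12\ln2 .$$
Hence $a_k(t)/k$ differs from $\operatorname{tr}\ln^+\big(t|T^k|^{1/k}\big)$ by at most $h\ln(2)/k$. The operators $|T^k|^{1/k}$ are uniformly bounded, so Theorem 1.1 gives
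$$\lim_{k\to\infty}\frac{a_k(t)}k=\int\ln^+|t\zeta|\,d\mu_T(\zeta).$$

For $|\lambda|=1$, the rule $g\mapsto\lambda^{\phi(g)}g$ defines a trace-preserving automorphism of $\mathcal N(\pi)$ that sends $T$ to $\lambda T$. Thus $\mu_T$ is invariant under rotations. By Jensen's formula, the last integral equals
$$\int\ln|1-t\zeta|\,d\mu_T(\zeta)=\ln\det(1-tT).$$
Now apply (1.2). ∎

## 3. Upper bounds for the derivative of the monodromy

Let $Q$ be a free group with finite basis $S$, and let $X$ be a finite right $Q$-set. A *connection* is an element $u\in SU(2)^{X\times S}$. Its holonomies $u(p,w)$, for $p\in X$ and $w\in Q$, are determined by
$$u(p,ww')=u(p,w)\,u(pw,w').$$
It defines an orthogonal representation $\lambda_u$ of $Q$ on $\mathfrak{su}(2)^X$ by
$$(\lambda_u(w)\xi)(p)=\operatorname{Ad}(u(p,w))\,\xi(pw).$$

Let $\alpha\colon Q'\to Q$ be a homomorphism of based free groups. Regard $X$ as a $Q'$-set through $\alpha$. Then $\alpha$ induces a smooth map $\alpha^*$ on connections, given by $(\alpha^*u)(p,w)=u(p,\alpha(w))$.

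**Lemma 3.1.** *The derivative $d_u\alpha^*$ is the image under $\lambda_u$ of the Fox matrix of $\alpha$. In particular, its norm is bounded by a constant depending only on $\alpha$.*

*Proof.* For a variation $\dot u$, put $\xi_w(p)=\dot u(p,w)u(p,w)^{-1}$. Then $\xi_{ww'}=\xi_w+\lambda_u(w)\xi_{w'}$. Therefore $\xi_w=\sum_{s\in S}\lambda_u(\partial w/\partial s)\,\xi_s$. ∎

Now let $X$ be a finite $\pi_1(F)$-set, regarded as a $P$-set. Call a connection *$\delta$-flat* if $|u(p,\partial)-1|\le\delta$ for every $p\in X$.

**Theorem 3.2** (Uniform bound for the derivative). *For every $l\ge1$ there are a number $\delta>0$ and a finite set $B\subset\pi_1(F)\setminus\{1\}$ with the following property. Let $X$ be a finite $\pi_1(F)$-set on which no element $f^j(b)$, with $b\in B$ and $j\ge0$, has a fixed point. Then for every $\delta$-flat connection $u$ and every positive multiple $k$ of $l$,*
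$$\ln\Lambda\big(d_u(f^k)^*\big)\le 3\,|X|\cdot\frac kl\cdot(a_l+1).$$

*Proof.* We first treat $k=l$. Choose $R$ so that $A_l^*A_l$ has norm at most $R$ in every unitary representation of $P$. Choose a real polynomial $q$ with
$$\big|q(s)-\tfrac12\ln(1+s)\big|\le\frac1{8h}\qquad\text{for }s\in[0,R].$$
Write the sum of the diagonal entries of $q(A_l^*A_l)$ as $\sum_{w\in W}r_ww$, where $W\subset P$ is finite. Let $W_0\subset W$ consist of the elements that are trivial in $\pi_1(F)$. Let $B$ be the image of $W\setminus W_0$ in $\pi_1(F)$.

Taking the trace in $\mathcal N(\pi)$ gives
$$\Big|a_l-\sum_{w\in W_0}r_w\Big|\le\frac14 .$$
Lemma 3.1 gives
$$\frac{\ln\Lambda(d_u(f^l)^*)}{3|X|}\le\frac{\ln\det\big(1+\lambda_u(A_l^*A_l)\big)}{6|X|}\le\frac14+\sum_{w\in W}r_w\,\frac{\operatorname{Tr}\lambda_u(w)}{3|X|}.$$

An element of $W\setminus W_0$ has no fixed point in $X$, so its trace vanishes. An element $w\in W_0$ is a product of some number $n_w$ of conjugates of $\partial^{\pm1}$. Since $\|\lambda_u(\partial)-1\|\le2\delta$, its normalized trace differs from $1$ by at most $2n_w\delta$. The case $k=l$ follows if we choose $\delta$ with
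$$\sum_{w\in W_0}2n_w|r_w|\,\delta\le\tfrac12 .$$

Now twist the action on $X$ by $f^j$. The elements of $B$ still have no fixed points. The connection $(f^j)^*u$ is still $\delta$-flat, because $f(\partial)=\partial$. Thus the case $k=l$ applies to each of the $k/l$ factors in the chain rule. The theorem follows because $\Lambda$ is submultiplicative. ∎

Note that $\delta$ does not depend on $k$.

## 4. Upper bounds for instanton homology

Let $H_1$ be a ball with $g\ge1$ handles. Put a base point on $\Sigma=\partial H_1$, in the ball. Choose a one-vertex cell structure on $\Sigma$ with one 2-cell and the following edges. The loop $c_j$ runs once over the $j$-th handle. The loop $m_j$ runs to the foot at which $c_j$ enters this handle, around that foot, and back. We fix these data once for each $g$.

Let $Y=H_0\cup_\Sigma H_1$ be a Heegaard splitting, and let $S$ be a basis of $\pi_1(H_0)$. Let $N\to Y$ be a $d$-sheeted covering, with fiber $X$ over the base point. Put
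$$E=X\times\{1,\dots,g\},\qquad n=|E|=gd .$$
We view $(p,j)\in E$ as an edge from $p$ to $pc_j$. Restricting connections from $H_0$ to $\Sigma$ defines
$$\Phi\colon SU(2)^{X\times S}\to SU(2)^E\times SU(2)^E,\qquad u\mapsto\big(u(p,c_j),\,u(p,m_j)\big)_{(p,j)\in E}.$$
The source has dimension $3n$ and the target has dimension $6n$.

**Theorem 4.1** (Upper bound from a Heegaard splitting). *For every $g\ge1$ and $\eta>0$ there is a constant $C(g,\eta)$ with the following property. For all $Y$ and $N$ as above such that no $c_j$ has a fixed point in $X$,*
$$\dim I^\#(N)\le C(g,\eta)^d\cdot\max\big\{J(d_u\Phi)\ \big|\ |u(p,m_j)-1|\le\eta\text{ for all }(p,j)\in E\big\}.$$

The proof occupies the rest of this section. The constants $C_1,C_2,\dots$ depend only on $g$.

### 4.1. Adding a three-torus on each sheet

Let $H_0'$, $H_1'$ and $\Sigma'$ be the preimages of $H_0$, $H_1$ and $\Sigma$ in $N$. Near every $p\in X$, attach a copy of $T^2\times[0,1]$ to $H_i'$ by boundary connected sum. Call the result $Z_i$.

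The boundary of $Z_i$ consists of $d$ tori and the surface $\widehat\Sigma=\Sigma'\#^dT^2$. Gluing corresponding components gives
$$Z=Z_0\cup Z_1=N\#^dT^3 .$$
Let $\gamma$ consist of one circle factor in each $T^3$, transverse to the tori. Theorem 1.3 (1) implies
$$\dim I^\#(N)\le\dim I_*(Z,\gamma). \tag{4.2}$$

Give $\Sigma\#T^2$ the one-vertex cell structure with two additional edges $a,b$, and lift it to $\widehat\Sigma$. Each 2-cell contains one point of $\gamma$. A twisted flat connection on $\widehat\Sigma$, trivialized over $X$, labels the edges by elements of $SU(2)$ so that the product around each 2-cell is $-1$. Let $\mathcal M$ be the space of these labelings modulo the gauge group $SU(2)^X$.

Let $L_i\subset\mathcal M$ consist of the connections that extend over $Z_i$. A labeling lies in $L_i$ exactly when both of the following hold:

- at every vertex, the labels of $a$ and $b$ anticommute;
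- the remaining labels come from a flat connection on $H_i'$.

Any anticommuting pair of unit quaternions is conjugate to $(\mathbf i,\mathbf j)$, by an element that is unique up to sign. Label all lifts of $a$ by $\mathbf i$ and all lifts of $b$ by $\mathbf j$. We obtain finite coverings
$$v_0\colon SU(2)^{X\times S}\to L_0,\qquad v_1\colon SU(2)^E\to L_1 ,$$
where the remaining labels of $v_0(u)$ are $\Phi(u)$ and those of $v_1(y)$ are $(y,1)$. All points of $L_i$ are irreducible, so $\mathcal M$ is smooth near them.

Each of the tori has zero cohomology with coefficients in the adjoint representation. The group $\pi_1(Z_i)$ is a free product of a free group and the torus groups, and $\pi_1(\widehat\Sigma)$ maps onto it. It follows that restriction identifies $H^1(Z_i;\operatorname{ad})$ with the tangent space of $L_i$.

### 4.2. A local family of perturbations

Let $e=(p,j)\in E$. Its endpoints $p$ and $pc_j$ are distinct by hypothesis. For $\alpha,\beta\in\{a,b,ab\}$, take a curve of slope $\alpha$ in the torus summand at $p$ and a curve of slope $\beta$ in the summand at $pc_j$. Let $\kappa(e,\alpha,\beta)\subset\widehat\Sigma\setminus\gamma$ be their band sum along an arc running once over the handle $e$.

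This is a simple closed curve. It crosses the meridian circle of the handle $e$ twice, in opposite directions, and crosses no other meridian circle. We choose these curves from a finite list of models depending only on $g$. Edges without a common endpoint then give disjoint curves.

Color $E$ with $4g$ colors so that edges with a common endpoint have different colors. For each color and each pair $(\alpha,\beta)$, place the corresponding curves in a separate level of a collar of $\widehat\Sigma$. This uses $36g$ levels.

A parameter $\tau=(\tau_e)\in(\mathbb R^9)^E$ now defines a holonomy perturbation. Let $\psi_\tau$ be the composition of twist flows from the $Z_1$-side of the collar to the $Z_0$-side. It acts on labelings and on $\mathcal M$.

**Lemma 4.3.** *If $L_0$ and $\psi_\tau(L_1)$ are transverse, then*
$$\dim I^\#(N)\le 2^d\cdot|L_0\cap\psi_\tau(L_1)| .$$

*Proof.* By Subsection 1.4, a critical point determines a point of $L_0\cap\psi_\tau(L_1)$. That point determines the connections on $Z_0$, on $Z_1$ and on the collar. There are two ways to glue along each of the $d$ tori, so each intersection point comes from at most $2^d$ critical points.

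The adjoint cohomology of the tori vanishes, and $H^0(\widehat\Sigma;\operatorname{ad})=0$. The Mayer–Vietoris sequence therefore identifies the kernel of the Hessian with $TL_0\cap T\psi_\tau(L_1)$, which is zero. Apply Theorem 1.3 (2) and (4.2). ∎

For $0<r\le1$ put
$$U_r=\{\tau\in(\mathbb R^9)^E\mid|\tau_e|<r\text{ for all }e\in E\}.$$
Start with the labeling $v_1(y)$ and apply $\psi_\tau$ with $\tau\in U_r$. If $r$ is small in terms of $g$, the new labels of $(a,b)$ at every vertex are close to $(\mathbf i,\mathbf j)$.

Apply the Gram–Schmidt process to the imaginary parts of these two labels. At each vertex there is a unique gauge transformation close to $1$ that takes the resulting orthonormal pair to $(\mathbf i,\mathbf j)$. Perform these gauge transformations and record the labels of the lifts of $c_j$ and $m_j$. This defines a smooth map
$$\Psi\colon SU(2)^E\times U_r\to SU(2)^E\times SU(2)^E,\qquad\Psi(y,0)=(y,1).$$

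The number of levels is bounded in terms of $g$. So are the combinatorial length of each curve and the number of crossings on each edge. Hence $\Psi$ has the following locality property.

> **(L)** Each component of $\Psi$ is obtained by applying a smooth function to at most $C_1$ components of $(y,\tau)$. The functions belong to a finite list depending only on $g$. Each component of $(y,\tau)$ is used at most $C_1$ times.

A matrix with at most $m$ nonzero entries in each row and column, all of absolute value at most $s$, has operator norm at most $ms$. Thus (L) gives, for small $r$,
$$\|d\Psi\|\le C_2,\qquad|\Psi(y,\tau)_e-(y_e,1)|\le C_2r\quad\text{for all }e\in E. \tag{4.4}$$

**Lemma 4.5.** *Let $\tau\in U_r$. Suppose that the square matrix $(d_u\Phi,\,d_y\Psi)$ is invertible at every solution $(u,y)$ of $\Phi(u)=\Psi(y,\tau)$. If $\nu(\tau)$ denotes the number of solutions, then*
$$\dim I^\#(N)\le2^d\,\nu(\tau).$$

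*Proof.* Suppose that $\psi_\tau(v_1(y))$ lies in $L_0$. The labels of $a$ and $b$ then anticommute, so our gauge transformation takes them exactly to $(\mathbf i,\mathbf j)$. The remaining labels equal $\Phi(u)$ for some $u$. Hence every intersection point comes from a solution.

The gauge condition determines a labeling up to the finite group $\{\pm1\}^X/\{\pm1\}$, which acts freely. It therefore defines a smooth map from a neighborhood of the intersection point in $\mathcal M$ to $SU(2)^E\times SU(2)^E$. Locally, the compositions of this map with $v_0$ and $\psi_\tau\circ v_1$ are $\Phi$ and $\Psi(\,\cdot\,,\tau)$.

A nonzero common tangent vector of $L_0$ and $\psi_\tau(L_1)$ would thus give a nonzero vector in the kernel of $(d_u\Phi,d_y\Psi)$. So the intersection is transverse, and Lemma 4.3 applies. ∎

### 4.3. A uniform density estimate

**Lemma 4.6.** *Let $e=(p,j)\in E$. At $(y,0)$, the derivative of the component of $\Psi$ belonging to $(p,m_j)$ has the form*
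$$(\dot y,\dot\tau)\mapsto K_e\dot\tau_e ,$$
*where $K_e\colon\mathbb R^9\to\mathfrak{su}(2)$ satisfies $K_eK_e^*=8\cdot\operatorname{id}$.*

*Proof.* For $\tau=0$ this component is identically $1$, so there is no term in $\dot y$. Since the holonomy is $1$, conjugating it has no effect to first order. We may therefore ignore both the gauge transformation and the path joining $p$ to the meridian circle. Only the nine curves $\kappa(e,\alpha,\beta)$ cross that circle.

Let $\mathbf a,\mathbf b\in\{\mathbf i,\mathbf j,\mathbf k\}$ correspond to $\alpha,\beta$, and put $\mathbf b'=y_e\mathbf b\,y_e^{-1}$. For the connection $v_1(y)$, all meridians have trivial holonomy. The holonomies in each torus summand lie in the quaternion group of order eight.

Base $\kappa(e,\alpha,\beta)$ at each of its two crossings and transport to $p$. The resulting holonomies are $\pm\mathbf b'\mathbf a$ and $\pm\mathbf a\mathbf b'$, with the same sign. The crossings have opposite directions. Hence the corresponding column of $K_e$ is
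$$\pm\big(\operatorname{Im}(\mathbf a\mathbf b')-\operatorname{Im}(\mathbf b'\mathbf a)\big)=\pm2\,\mathbf a\times\mathbf b' .$$
Both $\mathbf a$ and $\mathbf b'$ run through orthonormal bases. For $\xi\in\mathfrak{su}(2)$ we get
$$|K_e^*\xi|^2=4\sum_{\mathbf a,\mathbf b'}\langle\xi\times\mathbf a,\mathbf b'\rangle^2=4\sum_{\mathbf a}|\xi\times\mathbf a|^2=8|\xi|^2 .\qquad∎$$

**Lemma 4.7.** *There is an $r_0>0$, depending only on $g$, such that for $r\le r_0$ the map $\Psi$ is a submersion and*
$$\int_{\Psi^{-1}(w)}\frac{1}{J(d\Psi)}\le C_3^{\,n}\qquad\text{for every }w\in SU(2)^E\times SU(2)^E.$$

*Proof.* Let $y^0$ be the first component of $w$, and suppose that the fiber is nonempty. By (4.4), every point of the fiber satisfies $y_e=\exp(\xi_e)y_e^0$ with $|\xi_e|<2C_2r$. Use the coordinates $\xi=(\xi_e)$ on this region. On the target, use exponential coordinates centered at $(y^0,1)$. For small $r$, these charts and their inverses have derivatives of norm at most $2$.

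Take the maps $K_e$ at the point $y^0$. Write $\tau_e=\tau_e'+\tau_e''$, where $\tau_e''\in\ker K_e$ and $\tau_e'\perp\ker K_e$. For fixed $\tau''$, the map $\Psi$ becomes a map $G_{\tau''}(\xi,\tau')$ from a convex open subset of $\mathbb R^{6n}$ to $\mathbb R^{6n}$.

By Lemma 4.6, the derivative of $G_0$ at the origin is
$$D=\begin{pmatrix}1&V\\0&K\end{pmatrix},$$
where $\|V\|\le C_2$ and $K/\sqrt8$ is an isometry. Hence $\|D^{-1}\|\le C_4$.

Everywhere in our region, each component of $(\xi,\tau)$ has size at most a constant times $r$. By (L), the same holds for each entry of $dG_{\tau''}-D$. That matrix has boundedly many nonzero entries in each row and column, so
$$\|dG_{\tau''}-D\|\le C_5r .$$
Choose $r_0$ with $C_5r_0\le1/(2C_4)$. Since the domain is convex, $G_{\tau''}$ is then injective. All singular values of its derivative are at least $1/(2C_4)$. In particular, $\Psi$ is a submersion.

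The fiber $\Psi^{-1}(w)$ is therefore a graph over a subset of the $\tau''$-space. That subset lies in a product of $n$ unit balls in $\mathbb R^6$. In our coordinates, the integral in question is
$$\int|\det dG_{\tau''}|^{-1}\,d\tau''\le(2C_4)^{6n}\cdot2^{6n}.$$
Passing back from the charts changes this by at most a constant to the power $n$. ∎

### 4.4. Averaging over the perturbations

*Proof of Theorem 4.1.* Choose $r\le r_0$ with $C_2r\le\eta$. By Lemma 4.7,
$$\mathcal S=\{(u,y,\tau)\mid\tau\in U_r,\ \Phi(u)=\Psi(y,\tau)\}$$
is a manifold of dimension $9n$. The hypothesis of Lemma 4.5 says exactly that $\tau$ is a regular value of the projection $\mathcal S\to U_r$. By Sard's theorem, it holds for almost every $\tau$.

Apply the area formula to this projection, and the coarea formula to the projection $(u,y,\tau)\mapsto u$. This gives the usual double fibration formula (see [6, Chapter 13])
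$$\int_{U_r}\nu(\tau)\,d\tau=\int_{SU(2)^{X\times S}}\ \int_{\Psi^{-1}(\Phi(u))}\frac{|\det(d_u\Phi,\,d_y\Psi)|}{J(d\Psi)}\ du .$$
By Hadamard's inequality and (4.4), the numerator is at most $C_2^{3n}J(d_u\Phi)$. Also by (4.4), the fiber is empty unless $|u(p,m_j)-1|\le\eta$ for all $(p,j)$.

Let $J_{\max}$ be the maximum in the statement of the theorem. Since $SU(2)$ has volume $2\pi^2$, Lemma 4.7 gives
$$\int_{U_r}\nu(\tau)\,d\tau\le\big(2\pi^2C_2^3C_3\big)^n\,J_{\max}.$$
The volume of $U_r$ is $(\omega r^9)^n$, where $\omega$ is the volume of the unit ball in $\mathbb R^9$. Averaging Lemma 4.5 over $U_r$ yields
$$\dim I^\#(N)\le2^d\Big(\frac{2\pi^2C_2^3C_3}{\omega r^9}\Big)^{gd}J_{\max}.$$
The number $r$ depends only on $g$ and $\eta$, so this proves the theorem. ∎

## 5. Proof of the main theorem

We first treat mapping tori.

**Theorem 5.1** (Main theorem). *Let $M$ be the mapping torus of an orientation-preserving diffeomorphism of a closed oriented surface of genus $h\ge1$, and let $\pi=\pi_1(M)$. For every $\varepsilon>0$ there is a normal subgroup $\pi_\varepsilon\subset\pi$ of finite index such that every finite covering $N\to M$ with $\pi_1(N)\subset\pi_\varepsilon$ satisfies*
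$$\frac{\ln\dim I^\#(N)}{[N:M]}\le-3\rho^{(2)}(\widetilde M)+\varepsilon=\frac{\operatorname{vol}(M)}{2\pi}+\varepsilon .$$

*Proof.* We use the notation of Subsection 1.2. The $k$-sheeted cyclic covering of $M$ is
$$Y_k=F\times[0,2]\big/\big((x,2)\sim(f^k(x),0)\big).$$
It has a Heegaard splitting of genus $g=2h+1$, given by
$$H_0=(F\setminus\operatorname{int}D_1)\times[0,1]\ \cup\ D_0\times[1,2],$$
$$H_1=(F\setminus\operatorname{int}D_0)\times[1,2]\ \cup\ D_1\times[0,1].$$
Since $f$ is the identity on $\Delta$, neither handlebody depends on $k$. Only the gluing does.

We have $\pi_1(H_0)=P*\langle s\rangle$, and we take $S=\{x_1,\dots,x_{2h},s\}$. Choose the loops $c_j,m_j$ on $\Sigma=\partial H_1$ independently of $k$. We arrange that $2h$ of the $c_j$ are freely homotopic in $H_1$ to nonseparating curves in the fiber, and that the last one goes once around the base circle. Then every $c_j$ is nontrivial in $\pi$.

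**Claim.** *There are constants $C'$ and $m$, independent of $k$, such that the following holds for every $d$-sheeted covering of $Y_k$ and every $u\in SU(2)^{X\times S}$. Write $u_P$ for the restriction of $u$ to $P$.*

*(a) If $|u(p,m_j)-1|\le\eta$ for all $(p,j)$, then $u_P$ is $m\eta$-flat.*

*(b) $J(d_u\Phi)\le(C')^d\cdot\Lambda\big(d_{u_P}(f^k)^*\big)$.*

The loop $\partial$ bounds the disc $D_1$ in $H_1$. In $\pi_1(\Sigma)$ it is therefore a product of a fixed number $m$ of conjugates of the $m_j^{\pm1}$. These act trivially on $X$, and (a) follows.

For (b), note that the inclusion $\Sigma\to H_0$ depends on $k$ only on $(F\setminus\Delta)\times\{2\}$, where it is given by $f^k$. Up to homotopy, each $c_j$ and $m_j$ is a concatenation of two kinds of pieces. The first are paths avoiding that subsurface. The second are loops in its closure, based at a fixed point of $\partial\Delta$.

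Hence the images of $c_j$ and $m_j$ in $\pi_1(H_0)$ are words in $x_i$, $f^k(x_i)$ and $s$, and these words do not depend on $k$. So $\Phi$ is the composition of
$$\Gamma\colon u\mapsto\big(u,\ (f^k)^*u_P\big)$$
with the map induced by a fixed homomorphism of free groups. By Lemma 3.1, the derivative of the latter map has norm at most a constant $C''$.

Put $L=d_{u_P}(f^k)^*$, a square matrix of size $6hd$. Then
$$J(d_u\Phi)\le(C'')^{3gd}\det(1+L^*L)^{1/2}\le(C'')^{3gd}\,2^{3hd}\,\Lambda(L).$$
This proves the claim.

We now make four choices, in this order.

1. By Theorem 2.1, choose $l$ with $3(a_l+1)/l\le\operatorname{vol}(M)/2\pi+\varepsilon/2$.
2. Let $\delta$ and $B$ be given by Theorem 3.2 for this $l$, and put $\eta=\delta/m$.
3. Choose a multiple $k$ of $l$ with $\ln\big(C(g,\eta)\,C'\big)/k\le\varepsilon/2$.
4. The group $\pi$ is residually finite. Choose a normal subgroup $\pi_\varepsilon$ of finite index that lies in $\pi_1(Y_k)$ and contains no element of $B\cup\{c_1,\dots,c_g\}$.

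Let $\pi_1(N)\subset\pi_\varepsilon$. Then $N$ is a $d$-sheeted covering of $Y_k$, where $[N:M]=kd$. Every stabilizer of a point of the fiber $X$ lies in $\pi_\varepsilon$. Hence no $c_j$ has a fixed point in $X$. For $b\in B$, the element $f^j(b)=z^jbz^{-j}$ has no fixed point either, since $\pi_\varepsilon$ is normal in $\pi$.

Theorem 4.1, the claim and Theorem 3.2 now give
$$\ln\dim I^\#(N)\le d\ln\big(C(g,\eta)\,C'\big)+3d\,\frac kl\,(a_l+1). \tag{5.2}$$
Dividing by $kd$ finishes the proof. ∎

**Remark 5.3** (The role of the cyclic covering). The factor $k$ makes the first term of (5.2) negligible compared with $[N:M]$. An arbitrary exhausting tower, for example a congruence tower, need not factor through long cyclic coverings of a fibered manifold. Our argument gives no bound in terms of $L^2$-torsion for such towers.

**Remark 5.4** (Graph manifolds). Theorem 5.1 does not assume positive volume. It shows that $\dim I^\#$ grows subexponentially in every cofinal tower of a closed aspherical graph manifold that is virtually fibered.

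*Proof of Theorem 0.2 and Corollary 0.3.* Since $\operatorname{vol}(M)>0$, the manifold $M$ is aspherical and is not a graph manifold. By Agol [1], Wise [24] and Przytycki–Wise [22], it has a finite covering $M'$ that fibers over the circle, with connected fiber of genus at least one.

Apply Theorem 5.1 to $M'$, and let $M_\varepsilon$ be the covering corresponding to $\pi_\varepsilon$. Since $\operatorname{vol}(M')=[M':M]\operatorname{vol}(M)$, dividing the inequality by $[M':M]$ gives Theorem 0.2. A cofinal tower eventually factors through each $M_\varepsilon$, which gives the corollary. ∎
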